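\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Mnum}{\mathcal{M}_{\mathrm{num}}}
\newcommand{\Ksp}{K_0^{\mathrm{sp}}(Var)}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\gt}{\mathrm{gt}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\fg}{\mathfrak{g}}
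\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Finite-dimensionality in Grothendieck rings]
{Finite-dimensionality in the Grothendieck rings\\ of motives and varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that motivic zeta functions are always rational over the
Grothendieck ring of numerical motives, and that they need not be rational over
the largest $\lambda$-ring quotient of the Grothendieck ring of varieties.
\end{abstract}

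\maketitle

Kapranov asked in \cite{Kap} whether the zeta function
$\zeta_t(X)=\sum[S^nX]t^n$ of a variety is rational. Over the Grothendieck
ring of varieties the answer is no \cite{LL03,LL04,Sh}, and for varieties over
$\QQ$ it is still no after the class $\LL$ of the affine line is inverted
\cite{LL20}. Rationality is nevertheless expected once varieties are replaced
by motives. It would follow if every element of the $\lambda$-ring
$K_0(\calM)$ of Chow motives were finite-dimensional, a possibility raised by
Mazza and Weibel in \cite[\S2]{MW}. Larsen and Lunts proposed another remedy
in \cite[\S8]{LL04}: pass to the largest quotient $\Ksp$ of $K_0(Var)$ which
is a $\lambda$-ring. Writing $\Mnum$ for motives modulo numerical
equivalence, we have in characteristic zero a chain of ring homomorphisms
\[
K_0(Var)\longrightarrow \Ksp\longrightarrow K_0(\calM)\longrightarrow
K_0(\Mnum).
\]
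This paper settles the rationality question in the second and the fourth of
these rings.

Our first result is that, over any field, \emph{every element of
$K_0(\Mnum)$ is finite-dimensional} (Theorem \ref{thm:num}). Hence the zeta
function of every numerical motive is rational, and that of a smooth
projective variety satisfies the expected functional equation. No conjecture
is assumed. To our knowledge this was previously known only for motives which
are finite-dimensional in the sense of Kimura and O'Sullivan
\cite{Ki,An,Kahn}. That all numerical motives have this property follows from
the algebraicity of the K\"unneth projectors \cite{Ja,AK}, which is known over
finite fields \cite{KM}. Bondarko \cite{Bo18} deduced it, together with
rationality over $K_0(\calM)$ for motives of varieties, from the
conservativity conjecture.

Our second result is that the remedy of Larsen and Lunts fails, although it
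does dispose of their first counterexample, a product of two curves.
Over $\CC$, \emph{the free $\lambda$-ring on uncountably many generators is a
retract of $\Ksp$} (Theorem \ref{thm:retract}). Modulo $\LL$, a variety of
general type is Schur-finite in $\Ksp$ exactly when it is birational to a
variety built from curves by products and symmetric powers. In dimensions two
and three the words ``modulo $\LL$'' can be dropped (Theorem
\ref{thm:criterion}).

The question for the third ring $K_0(\calM)$ is not settled here. The
Kimura--O'Sullivan conjecture predicts that $K_0(\calM)=K_0(\Mnum)$, and we
show that nilpotence of numerically trivial correspondences alone would
suffice for a positive answer.

Section~1 isolates the kind of even element which gives a functional
equation. In Section~2 we study $K_0$ of a semisimple tensor category, and in
Section~3 we apply this to motives. Section~4 proves a unique factorization
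theorem for varieties of general type under products and symmetric powers.
It is used in Section~5 to construct the retraction.

\subsection*{Notation}

Our terminology is that of \cite{MW}; in particular, $\lambda$-rings are
special. We put $\sigma_t(x)=\sum\sigma^n(x)t^n=\lambda_{-t}(x)^{-1}$.
An element $x$ is {\it even} if $\lambda_t(x)$ is a polynomial, and
{\it finite-dimensional} if it is a difference of two even elements. It is
{\it Schur-finite} if the Schur operations satisfy $s_\pi(x)=0$ for all
partitions $\pi$ containing a fixed one. By the splitting principle, the
finite-dimensional elements form a subring stable under the $\lambda^n$ and
$\sigma^n$. They are Schur-finite \cite[\S4]{MW}.

A power series $f$ is {\it rational} if $qf$ is a polynomial for some
polynomial $q$ with $q(0)=1$. If $x$ is finite-dimensional then
$\sigma_t(x)$ is rational.

A {\it tensor category} over a field $F$ of characteristic zero is a rigid,
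idempotent-complete, $F$-linear symmetric monoidal category with
$\End(\mathbf1)=F$. Its $K_0$ is a $\lambda$-ring with
$\sigma^n[A]=[\Sym^nA]$ \cite[4.1]{He}, and duality gives a $\lambda$-ring
involution $x\mapsto x^\vee$. We call the category {\it semisimple} if it is
abelian, its hom-spaces have finite dimension, and each object is a finite
sum of simple objects. An object is {\it Schur-finite} if some Schur functor
kills it.

\section{Reciprocal elements}

In this section $R$ is a $\lambda$-ring with an involution $x\mapsto x^\vee$.
We record the formal reason for the functional equation; compare
\cite{He,Kahn}.

\begin{Definition}
An element $a\in R$ is {\it reciprocal} of degree $m$ if $\lambda^i(a)=0$ for
$i>m$ and
\[ \lambda^m(a)\,\lambda_t(a^\vee)=t^m\lambda_{1/t}(a). \]
\end{Definition}

Such an element is even, and the coefficient of $t^m$ shows that
$\lambda^m(a)$ is a unit. Since $\lambda_t$ takes sums to products, a sum of
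reciprocal elements is reciprocal. If $f:R\to R'$ is an injective map of
$\lambda$-rings with involution, then $a$ is reciprocal if and only if $f(a)$
is.

\begin{Example}\label{ex:group}
Let $G_0$ be a complex linear algebraic group and $\eps$ a central element
with $\eps^2=1$. We write $\Rep(G_0,\eps)$ for the category of
representations of $G_0$, regarded as super vector spaces with the grading
defined by $\eps$. As a ring, its $K_0$ is the usual representation ring
$R(G_0)$.

If $W$ is purely even of dimension $m$ then $[W]$ is reciprocal, because
$\wedge^mW\otimes\wedge^iW^\vee\cong\wedge^{m-i}W$. If $W$ is purely odd then
$-[W]$ is reciprocal. Indeed, $\lambda^i(-[W])$ is $(-1)^i$ times the class
of the ordinary $i$th exterior power of $W$.
\end{Example}

\begin{Lemma}\label{lem:fe}
Let $x=a-b$, where $a$ and $b$ are reciprocal of degrees $m$ and $n$, and put
$\delta=\lambda^m(a)/\lambda^n(b)$. Then $\sigma_t(x)$ is rational, and in
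the total ring of fractions of $R[t]$ we have
\[ \sigma_t(x^\vee)=(-t)^{n-m}\,\delta\,\sigma_{1/t}(x). \]
\end{Lemma}

\begin{proof}
We have $\sigma_t(x)=\lambda_{-t}(b)/\lambda_{-t}(a)$, and similarly for
$x^\vee$. Now substitute
$\lambda_{-t}(a^\vee)=(-t)^m\lambda_{-1/t}(a)/\lambda^m(a)$ and the
corresponding formula for $b$.
\end{proof}

\section{$K_0$ of semisimple tensor categories}

The purpose of this section is to prove the following theorem.

\begin{Theorem}\label{thm:ss}
Let $\calA$ be a semisimple tensor category over $\QQ$ in which every object
is Schur-finite. Then every element of $K_0(\calA)$ is a difference of two
reciprocal elements. In particular, it is finite-dimensional.
\end{Theorem}

The objects of $\calA$ need not be finite-dimensional, and semisimplicity
cannot be omitted. Here are the two basic examples.

\begin{Example}\label{ex:osp}
The representations of the supergroup $OSp(1|2)$ are semisimple. The standard
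representation $U$ is simple, with even part of dimension one and odd part of
dimension two. Thus $U$ is not the sum of an even and an odd object. However,
$1-[U]$ is an even element of $K_0$, so $[U]$ is finite-dimensional.
\end{Example}

\begin{Example}
Let $x$ be the class of the standard representation of $GL(1|1)$. On the
diagonal torus, with coordinates $u,v$, the series $\sigma_t(x)$ has
supercharacter $(1-vt)/(1-ut)$. Every supercharacter is constant on the
scalars $u=v$, because their Lie algebra is spanned by a supercommutator. A
denominator $q(t)$ for $\sigma_t(x)$ would vanish at $t=1/u$. Setting $u=v$,
we would get a nonzero polynomial with constant coefficients vanishing at
$1/u$ for every $u$. So $\sigma_t(x)$ is not rational; compare \cite{KKT}.
\end{Example}

We first work over $\CC$, where we can use two structure theorems. Deligne
proved in \cite[0.6]{De} that an abelian tensor category over $\CC$ which is
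generated by one object, and whose objects are Schur-finite, has the form
$\Rep(G,\eps)$ for an affine algebraic supergroup $G$. By
\cite[Thm.\,3]{We}, this category can be described in terms of the underlying
algebraic group $G_0$ and the Lie superalgebra $\fg=\fg_0\oplus\fg_1$. The
element $\eps$ is central in $G_0$, has square one, and acts by $-1$ on
$\fg_1$. An object is an object of $\Rep(G_0,\eps)$ with a
$G_0$-equivariant action of $\fg$ extending that of $\fg_0$. Forgetting
$\fg_1$ gives a map of $\lambda$-rings with involution
\[ \rho:K_0(\Rep(G,\eps))\longrightarrow K_0(\Rep(G_0,\eps))=R(G_0). \]

Suppose from now on that $\Rep(G,\eps)$ is semisimple. Weissauer
\cite[Thm.\,2]{We}, building on Djokovi\'c and Hochschild \cite{DH}, proved
that $G_0$ is then reductive and that $\fg$ modulo its center is a product of
simple Lie algebras and superalgebras $\osp(1|2n)$. The center is a direct
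factor, since the adjoint representation is semisimple. Its odd part acts
nilpotently, so it kills every simple object and must vanish. Therefore
\[
\fg=\fh\oplus\fs_1\oplus\dots\oplus\fs_r,\qquad
\fs_i\cong\osp(1|2n_i)=\mathfrak{sp}(V_i)\oplus V_i,
\]
where $\fh$ is an ordinary Lie algebra. The group $G_0$ permutes the $\fs_i$.

The subalgebra $\bigoplus\mathfrak{sp}(V_i)$ is the Lie algebra of a
connected normal subgroup $N$ of $G_0$. The simply connected group
$\prod\Sp(V_i)$ acts faithfully on $\fg_1=\bigoplus V_i$, so
$N=\prod\Sp(V_i)$. Let $H$ be the kernel of the action of $G_0$ on $\fg_1$.
It is normal, has Lie algebra $\fh$, and meets $N$ trivially. Hence
\[ G_0'=H\times N \]
is a normal subgroup of finite index in $G_0$. It contains $\eps$, because
$\eps$ and $(-1,\dots,-1)\in N$ have the same action on $\fg_1$. We write
$G'$ for the supergroup $(G_0',\fg)$, and $\rho'$ for its restriction map.

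The next two lemmas are classical for $\osp(1|2n)$ itself; see \cite{SV}.
The first is needed here for disconnected groups.

\begin{Lemma}\label{lem:inj}
The map $\rho$ is injective.
\end{Lemma}

\begin{proof}
Let $\Omega$ be the open set of $g\in G_0$ which fix no nonzero vector of
$\fg_1$. We first show that $\Omega$ meets every coset $gN$, so that it is
dense. For each cycle of $g$ on the set of the $V_i$, choose one index $i$,
and let $f$ be the length of the cycle. Take $s\in N$ with nontrivial
components $s_i$ only at the chosen indices. The fixed vectors of $gs$
belonging to a cycle correspond to the fixed vectors of $g^fs_i$ on $V_i$.
Since $g^f$ normalizes $\Sp(V_i)$, it acts on $V_i$ as a scalar multiple of a
symplectic transformation. So we can choose $s_i$ in such a way that $1$ is
not an eigenvalue of $g^fs_i$.

Now suppose that $\rho(\sum n_j[M_j])=0$, where the $M_j$ are pairwise
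non-isomorphic simple objects. For $g\in G_0$ and $u$ in the enveloping
algebra $U(\fg)$, set
\[ \tau(g,u)=\sum n_j\str(gu\,|\,M_j). \]
We claim that $\tau=0$. By assumption $\tau(g,1)=0$ for all $g$. If
$\tau(g,u)=0$ for all $g$, then differentiation in $g$ gives
$\tau(g,\xi u)=0$ for all $\xi\in U(\fg_0)$. It is therefore enough to treat
$u=y_1\cdots y_p$ with $y_i\in\fg_1$, and we use induction on $p$. If $p$ is
odd then $gu$ is an odd operator, and its supertrace is zero.

If $p>0$ is even, write $u=yv$ with $v=y_2\cdots y_p$. Then $yv+vy$ is a
$U(\fg_0)$-linear combination of products of $p-2$ odd elements, so
$\tau(g,yv)=-\tau(g,vy)$. The operators $gv$ and $y$ are both odd, so
$\str(gvy)=-\str(ygv)$. Combining these two facts, we get
\[ \tau(g,yv)=\tau\bigl(g,\Ad(g^{-1})(y)\,v\bigr)
\quad\text{for all }y\in\fg_1. \]
For $g\in\Omega$ the map $1-\Ad(g^{-1})$ is bijective on $\fg_1$, so
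$\tau(g,yv)=0$ for all $y$. By density this holds for all $g$, and the claim
follows.

The operators $gu$ span a subalgebra of $\prod\End_\CC(M_j)$ which contains
$\eps$. Submodules and homomorphisms for this algebra therefore respect the
gradings, and the $M_j$ are pairwise non-isomorphic simple modules over it.
By the density theorem, it is all of $\prod\End_\CC(M_j)$. Hence $\tau=0$
forces every $n_j$ to vanish.
\end{proof}

\begin{Lemma}\label{lem:surj}
The map $\rho'$ is surjective.
\end{Lemma}

\begin{proof}
The ring $R(G_0')=R(H)\otimes\bigotimes R(\Sp(V_i))$ is generated by $R(H)$
and the ordinary exterior powers $\wedge^jV_i$. A representation of $H$
extends to $G'$, with $N$ and the $\fs_i$ acting trivially. The standard
representation $U_i=\CC\oplus V_i$ of $\fs_i$ is also an object of
$\Rep(G',\eps)$, with the other factors acting trivially. Because $V_i$ is
odd, $\Sym^jU_i$ restricts to $\bigoplus_{p\le j}\wedge^pV_i$. Thus
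$[\wedge^jV_i]=\rho'([\Sym^jU_i]-[\Sym^{j-1}U_i])$.
\end{proof}

\begin{Proposition}\label{prop:C}
If $\Rep(G,\eps)$ is semisimple, the class of every object $M$ is a
difference of two reciprocal elements of $K_0(\Rep(G,\eps))$.
\end{Proposition}

\begin{proof}
Induction from $G_0'$ to $G_0$ lifts to a functor
$\Ind:\Rep(G',\eps)\to\Rep(G,\eps)$, in which $y\in\fg$ acts on $g\otimes m$
by $g\otimes\Ad(g^{-1})(y)m$. Let $M_+$ and $M_-$ be the even and odd parts
of $M$; they are representations of $G_0$. By Lemma \ref{lem:surj} there is a
class $c$ such that $\rho'(c)$ is the restriction of $[M_+]$ to $G_0'$.
Put $a=\Ind(c)$ and $b=a-[M]$. Then
\[ \rho(a)=\bigl[M_+\otimes\CC[G_0/G_0']\bigr]=[M_+]+[W] \]
for some purely even representation $W$, and $\rho(b)=[W]-[M_-]$. Both
$\rho(a)$ and $\rho(b)$ are reciprocal, by Example \ref{ex:group}. By Lemma
\ref{lem:inj}, so are $a$ and $b$.
\end{proof}

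\begin{proof}[Proof of Theorem \ref{thm:ss}]
Let $\calA_\CC$ be the idempotent completion of $\calA\otimes\CC$. It is a
semisimple tensor category over $\CC$, and its objects are Schur-finite.
Applying Deligne's theorem and Proposition \ref{prop:C} to the subcategory
generated by each object, we see that every element of $K_0(\calA_\CC)$ is a
difference of two reciprocal elements.

The group $\Aut(\CC)$ acts on $K_0(\calA_\CC)$ by $\lambda$-ring
automorphisms commuting with duality. If $A$ is simple in $\calA$, then
$\End(A)\otimes\CC$ is a product of matrix algebras of the same size, which
$\Aut(\CC)$ permutes transitively. So $[A]$ becomes a positive multiple of
the sum of one orbit of simple objects of $\calA_\CC$. Each orbit arises from
exactly one $A$. It follows that $K_0(\calA)$ is a subring of
$K_0(\calA_\CC)$, that all orbits in $K_0(\calA_\CC)$ are finite, and that
every invariant element has a positive multiple in $K_0(\calA)$.

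Given $x\in K_0(\calA)$, write $x=a-b$ with $a$ and $b$ reciprocal in
$K_0(\calA_\CC)$. Let $a'\in K_0(\calA)$ be a positive multiple of the sum of
the conjugates of $a$. Both $a'$ and $a'-a$ are sums of conjugates of $a$, so
they are reciprocal. Hence $b'=a'-x=b+(a'-a)$ is a reciprocal element of
$K_0(\calA)$, and $x=a'-b'$.
\end{proof}

\section{Numerical motives}

Let $k$ be any field. We write $\calM$ and $\Mnum$ for the categories of
motives over $k$, with rational coefficients, modulo rational and numerical
equivalence. The class of the Lefschetz motive is again denoted by $\LL$.

\begin{Theorem}\label{thm:num}
Every element $x$ of $K_0(\Mnum)$ is a difference of two reciprocal elements.
In particular, $x$ is finite-dimensional and $\sigma_t(x)$ is rational.
\end{Theorem}

\begin{proof}
Jannsen proved in \cite{Ja} that $\Mnum$ is semisimple. Its objects are well
known to be Schur-finite. Indeed, $\ell$-adic cohomology is a faithful tensor
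functor from homological motives to finite-dimensional super vector spaces,
so homological motives are Schur-finite; and every numerical motive is a
summand of the image of a homological one. Thus Theorem \ref{thm:ss} applies.
\end{proof}

\begin{Corollary}
Let $X$ be a smooth projective variety of pure dimension $d$ and Euler
characteristic $\chi$. The series $Z(t)=\sum[\Sym^nh(X)]t^n$ is rational over
$K_0(\Mnum)$. There is a unit $\delta$ with $\delta^2=\LL^{d\chi}$ such that
\[ Z\bigl(1/\LL^dt\bigr)=(-t)^\chi\,\delta\,Z(t). \]
\end{Corollary}

\begin{proof}
Write $x=[h(X)]$ as $a-b$, with $a$ and $b$ reciprocal of degrees $m$ and
$n$. The categorical dimension is a $\lambda$-ring map to the binomial ring
$\QQ$. It sends a reciprocal element to its degree, so $\chi=m-n$. By
Poincar\'e duality $x^\vee=\LL^{-d}x$, so Lemma \ref{lem:fe} reads
$Z(1/\LL^dt)=(-\LL^dt)^\chi\delta^{-1}Z(t)$. Applying this formula twice
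gives $\delta^2=\LL^{d\chi}$.
\end{proof}

In characteristic zero there is a ring homomorphism
$K_0(Var)\to K_0(\calM)$, due to Gillet and Soul\'e \cite{GS}. Del Ba\~no and
Navarro showed in \cite{dBN} that it carries $\zeta_t$ to $\sigma_t$; see
also \cite[\S2]{MW}. This gives the following answer to Kapranov's question.

\begin{Corollary}
If $k$ has characteristic zero, the zeta function $\zeta_t(X)$ of every
quasi-projective variety becomes rational over $K_0(\Mnum)$.
\end{Corollary}

We now return to the question of Mazza and Weibel. Recall from \cite{Bo09}
that $K_0(\DM_{gm})\cong K_0(\calM)$ in characteristic zero. The hypothesis
of the next corollary is a consequence of the Kimura--O'Sullivan conjecture
\cite{Ki}. Nothing is assumed about the K\"unneth projectors.

\begin{Corollary}
If every numerically trivial endomorphism of a Chow motive over $k$ is
nilpotent, then every element of $K_0(\calM)$ is finite-dimensional.
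\end{Corollary}

\begin{proof}
The functor $\calM\to\Mnum$ is full, and idempotents and isomorphisms lift
modulo nil ideals. So this functor is bijective on isomorphism classes, and
$K_0(\calM)\cong K_0(\Mnum)$.
\end{proof}

\begin{Remark}
We have not shown that numerical motives are finite-dimensional as objects.
That would amount to excluding the factors $\osp(1|2n)$ from the supergroups
attached to $\Mnum$. The proof shows instead that, as in Example
\ref{ex:osp}, these factors do no harm in $K_0$.
\end{Remark}

\section{Products and symmetric powers}

From now on the ground field is $\CC$. Let $\calG$ be the monoid, under
products, of birational classes of irreducible varieties of general type. Its
unit is the point. In this section we describe $\calG$ together with the
operations $S^n$.

By \cite{BCHM}, each class in $\calG$ contains a unique {\it canonical
model}: a normal projective variety with canonical singularities and ample
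canonical class. A product of canonical models is a canonical model. The same
holds for symmetric powers in dimension at least two.

\begin{Lemma}\label{lem:can}
If $Z$ is a canonical model of dimension $d\ge2$, so is $S^nZ$.
\end{Lemma}

\begin{proof}
Let $Y$ be a resolution of $Z$. Arapura and Archava proved that $S^nY$ has
canonical singularities \cite[Prop.\,1]{AA}. Since $Y^n\to S^nY$ is \'etale
in codimension one, the canonical ring of a resolution of $S^nY$ is the ring
of $\Sigma_n$-invariants in the canonical ring of $Y^n$. Its Proj is
$Z^n/\Sigma_n$, which has the same dimension as $S^nY$.
\end{proof}

For a canonical model $A$, let $E(A)$ denote the algebra of endomorphisms of
the tangent bundle of the smooth locus $A_\reg$. As $A$ is normal and
$\Aut(A)$ is finite, $A_\reg$ has no nonzero vector fields and no nonconstant
regular functions. The K\"unneth formula on $A_\reg\times B_\reg$ therefore
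gives
\begin{equation}\label{eq:E}
E(A\times B)=E(A)\times E(B).
\end{equation}

The following result is close to known cancellation theorems such as
\cite{Fu}. We include a proof for completeness.

\begin{Proposition}\label{prop:free}
The commutative monoid $\calG$ is free on its indecomposable elements.
\end{Proposition}

\begin{proof}
Let $X=A\times B=A'\times B'$ be two decompositions into canonical models,
and fix a smooth point $x$ of $X$. We identify each of the four factors with
the corresponding fiber through $x$. By \eqref{eq:E}, the projector
$e\in E(X)$ onto the tangent bundle of $A'$ has the form $(e_A,e_B)$. So the
images of $A'$ in $A$ and in $B$ have dimensions equal to the ranks of $e_A$
and $e_B$, whose sum is $\dim A'$. Hence $A'$ is the product of these two
images. They are then equal to $A'\cap A$ and $A'\cap B$. By symmetry we get
\begin{align*}
A'&\cong(A'\cap A)\times(A'\cap B), & A&\cong(A'\cap A)\times(B'\cap A),\\
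B'&\cong(B'\cap A)\times(B'\cap B), & B&\cong(A'\cap B)\times(B'\cap B).
\end{align*}
The four intersections are of general type, being factors of varieties of
general type.

If $A$ and $A'$ are indecomposable, there are two possibilities. Either
$A=A'$ and $B=B'$ in $\calG$, or else $B=A'\times D$ and $B'=A\times D$ for
some $D\in\calG$. Uniqueness of factorization follows by induction on the
dimension, and existence is clear.
\end{proof}

We will recognize a symmetric power from its singularities; for smooth $Z$
these are studied in detail in \cite{BSV}. Let $Z$ be a canonical model of
dimension $d\ge2$, and let $n\ge2$. Write $\Delta\subset S^nZ$ for the locus
of cycles with a multiple point. It is irreducible of codimension $d$, and
birational to $Z\times S^{n-2}Z$. Near a general point of $\Delta$, the
variety $S^nZ$ is analytically the product of a manifold and $\CC^d/\{\pm1\}$,
so it is singular. Away from $\Delta$, the map $Z^n\to S^nZ$ is \'etale.
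Hence
\begin{equation}\label{eq:sing}
\Sing(S^nZ)=\Delta\cup\bigcup\nolimits_i\,(Z_i+S^{n-1}Z),
\end{equation}
where the $Z_i$ are the components of $\Sing Z$. The locus $\Delta$ is an
irreducible component, since its general point involves only smooth points of
$Z$. The codimension of $Z_i+S^{n-1}Z$ equals that of $Z_i$ in $Z$. So it is
at most $d$, with equality only if $Z_i$ is a point.

\begin{Proposition}\label{prop:indec}
If $Z\in\calG$ has dimension $d\ge2$ and $n\ge2$, then $S^nZ$ is
indecomposable in $\calG$.
\end{Proposition}

\begin{proof}
We pass to canonical models, using Lemma \ref{lem:can}. Suppose that
$S^nZ=A\times B$ with $A$ and $B$ of positive dimension. The map
$Z^n\to S^nZ$ is \'etale over the smooth locus, whose preimage has a
complement of codimension at least two. So the projector onto the tangent
bundle of $A$ pulls back to a $\Sigma_n$-invariant idempotent $e\in E(Z^n)$.
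By \eqref{eq:E} we have $e=(f,\dots,f)$ with $f\in E(Z)$, and $f\ne0,1$.

Each component of $\Sing(A\times B)$ has the form $A_0\times B$ or
$A\times B_0$. Interchanging $A$ and $B$ if necessary, we may assume that
$\Delta=A_0\times B$. Let $g:Z^n\to B$ be the projection. We can then choose
a point $z=(z_1,z_1,z_3,\dots,z_n)$, with $z_1,z_3,\dots,z_n$ distinct smooth
points, such that $g(z)$ is a smooth point of $B$.

Near $z$, the differential $dg:\im(1-e)\to g^*T_B$ is a map between vector
bundles of the same rank. It is an isomorphism away from the diagonal, which
has codimension $d\ge2$. Its determinant therefore vanishes nowhere, and it
is an isomorphism at $z$. On the other hand, let $v\ne0$ be a tangent vector
at $z_1$ with $f(v)=0$. The vector $w=(v,-v,0,\dots,0)$ lies in $\im(1-e)$.
The transposition $(12)$ fixes $z$, leaves $g$ invariant, and sends $w$ to
$-w$. Thus $dg(w)=0$, a contradiction.
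\end{proof}

\begin{Proposition}\label{prop:root}
Let $Z,Z'\in\calG$ have dimension at least two, and let $m,n\ge2$. If
$S^nZ=S^mZ'$ in $\calG$, then $m=n$ and $Z=Z'$.
\end{Proposition}

\begin{proof}
We again use canonical models, so that $S^nZ\cong S^mZ'$. By
\eqref{eq:sing}, $\dim Z$ is the largest codimension of a component of
$\Sing(S^nZ)$. Hence $\dim Z=\dim Z'$ and $m=n$. The isomorphism carries
$\Delta$ to a component of the same codimension, so in $\calG$ we have
\[
Z\times S^{n-2}Z=Z'\times S^{n-2}Z'\qquad\text{or}\qquad
Z\times S^{n-2}Z=S^{n-1}Z'.
\]
If $n=2$, either equation says that $Z=Z'$. If $n\ge3$, the second equation
contradicts Proposition \ref{prop:indec}, so the first holds, and we use
Proposition \ref{prop:free}. For $n=3$ the equation is
$Z\times Z=Z'\times Z'$, whence $Z=Z'$. For $n\ge4$, the classes $S^{n-2}Z$
and $S^{n-2}Z'$ are the only indecomposable factors of dimension greater than
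$\dim Z$ on the two sides. They are therefore equal, and may be cancelled.
\end{proof}

Curves behave differently. If $C$ is a smooth projective curve of genus $g$,
then $S^nC$ is smooth. It is of general type for $1\le n<g$, and birational
to $\mathrm{Jac}(C)\times\PP^{n-g}$ for $n\ge g$.

\begin{Lemma}\label{lem:curve}
If $1\le n<g$ then $S^nC$ is indecomposable in $\calG$. It is not birational
to $S^mZ$ for any $m\ge2$ and any $Z$ of dimension at least two.
\end{Lemma}

\begin{proof}
The variety $X=S^nC$ has $h^{1,0}=g$, and the wedge product
$\wedge^pH^0(X,\Omega^1)\to H^0(X,\Omega^p)$ is bijective for $p\le n$. These
properties are birational invariants of smooth projective varieties.

Suppose that $X$ is birational to $A\times B$, with $A$ and $B$ smooth and
projective of positive dimension. Any $\dim A+1$ one-forms on $A$ have wedge
product zero, and $\dim A+1\le n$. Hence $h^{1,0}(A)\le\dim A$. The same holds
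for $B$, so $g\le n$, which is false.

Suppose that $X$ is birational to $S^mZ$, with $Z$ smooth and projective.
Holomorphic forms on a resolution of $S^mZ$ are the invariant forms on $Z^m$
\cite{Fr}. This gives $h^{1,0}(Z)=g$ and
$\binom g2=h^{2,0}(X)=h^{2,0}(Z)+\binom g2$. So $Z$ has no holomorphic
two-forms, and its one-forms span a sheaf of rank at most one. Then any $m+1$
one-forms on $Z^m$ have wedge product zero. As $m<n<g$, this is again a
contradiction.
\end{proof}

\begin{Definition}
A variety of general type is {\it primitive} if it has dimension at least
two, is indecomposable in $\calG$, and is not birational to $S^nZ$ for any
$Z$ and any $n\ge2$. We write $\calP$ for the set of primitive classes.
\end{Definition}

If $S^nZ$ is of general type then so is its finite cover $Z^n$, and hence so
is $Z$. The results of this section can therefore be summarized as follows.

\begin{Theorem}\label{thm:ufd}
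The commutative monoid $\calG$ is free, and its basis is the disjoint union
of the following three sets:
\begin{enumerate}
\item the classes $S^nC$, where $C$ is a curve of genus $g$ and $1\le n<g$;
\item the classes $S^nZ$, where $Z\in\calG$, $\dim Z\ge2$ and $n\ge2$;
\item the set $\calP$.
\end{enumerate}
In the second case, the class determines both $n$ and $Z$.
\end{Theorem}

\begin{Example}\label{ex:prim}
A surface of general type is primitive unless it is birational to
$C\times D$ or to $S^2C$. In particular, every surface of general type with
$h^{1,0}=0$ is primitive. The smooth quintics in $\PP^3$ show that $\calP$
has the cardinality of the continuum.
\end{Example}

\section{The $\lambda$-ring of varieties}

Symmetric powers define a homomorphism $\zeta_t$ from the additive group of
$K_0(Var)$ to the multiplicative group $1+tK_0(Var)[[t]]$. With
$\sigma_t=\zeta_t$, the ring $K_0(Var)$ satisfies the addition formula of a
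$\lambda$-ring, but not the formulas for $\lambda^n(xy)$ and
$\lambda^m(\lambda^nx)$ \cite[\S8]{LL04}. In this section we examine what
happens when these are imposed.

\begin{Definition}
A {\it $\lambda$-measure} is a ring homomorphism $\mu$ from $K_0(Var)$ to a
$\lambda$-ring such that $\mu(\zeta_t(x))=\sigma_t(\mu(x))$ for all $x$. We
write $\Ksp$ for the target of the universal $\lambda$-measure. This is the
{\it specialization} of $K_0(Var)$ introduced in \cite{LL04}.
\end{Definition}

\begin{Example}\label{ex:curves}
Since $S^n\mathbb{A}^1=\mathbb{A}^n$, the class $\LL$ is a line element of
$\Ksp$, and $(\LL)$ is a $\lambda$-ideal. For a smooth projective curve $C$,
Kapranov showed in \cite{Kap} that $(1-t)(1-\LL t)\zeta_t(C)$ is a
polynomial. Thus $1+\LL-[C]$ is even, and $[C]$ is finite-dimensional. It
follows that every product of symmetric powers of curves is
finite-dimensional in $\Ksp$.
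\end{Example}

To pass from arbitrary varieties to $\calG$ we use the Lang map. Abramovich
proved in \cite{Ab} that the function field of an irreducible variety $Y$ has
a largest subfield which is the function field of a variety of general type.
We write $Y^\gt\in\calG$ for this variety. A finite extension of a field of
general type is of general type, so the subfield is algebraically closed in
$\CC(Y)$. Thus the general fibers of $Y\dashrightarrow Y^\gt$ are
irreducible.

\begin{Lemma}\label{lem:lang}
Let $Y$ and $Y'$ be irreducible quasi-projective varieties.
\begin{enumerate}
\item $(Y\times Y')^\gt=Y^\gt\times Y'^\gt$.
\item $(S^nY)^\gt=(S^n(Y^\gt))^\gt$.
\item If $C$ is a curve of genus $g\le n$, then $(S^nC)^\gt$ is a point.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The right side is of general type. Let $f:Y\times Y'\dashrightarrow W$ be
a dominant map to a variety of general type. The images of the
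$Y\times\{y'\}$ form a family covering $W$, and the general member of such a
family is of general type. So for general $y'$, the map $f(-,y')$ factors
through $Y^\gt$. The same holds with $Y$ and $Y'$ interchanged. Thus $df$
vanishes along the general fibers of
$Y\times Y'\dashrightarrow Y^\gt\times Y'^\gt$. These are irreducible, so $f$
factors through $Y^\gt\times Y'^\gt$.

(2) By (1), a subfield of general type of $\CC(S^nY)$ lies in
$\CC((Y^\gt)^n)$. It consists of $\Sigma_n$-invariants, so it lies in the
subfield $\CC(S^n(Y^\gt))$ of $\CC(S^nY)$.

(3) There are only finitely many dominant rational maps from a given variety
to a given variety of general type \cite{KO}. Such a map from a connected
algebraic group is therefore invariant under translations, so it is constant.
Since $S^nC$ is birational to $\mathrm{Jac}(C)\times\mathbb{A}^{n-g}$, we are
done.
\end{proof}

We need two more facts. Larsen and Lunts proved in \cite{LL03} that
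$K_0(Var)/(\LL)$ is the monoid ring on stable birational classes, a smooth
connected projective variety corresponding to its own class. Shein proved in
\cite[Thm.\,1.4]{Sh} that if $Y$ is smooth and projective, then $S^nY$ has
the same class as its resolutions in $K_0(Var)/(\LL)$.

Let $\Lambda_\calP$ be the free $\lambda$-ring on generators $x_P$,
$P\in\calP$. As a ring, it is the polynomial ring on the $\sigma^n(x_P)$,
$n\ge1$.

\begin{Theorem}\label{thm:retract}
There is a $\lambda$-measure $\phi:K_0(Var)\to\Lambda_\calP$ such that
$\phi(\LL)=0$, and $\phi[P]=x_P$ for every smooth projective primitive
variety $P$. Consequently $\Lambda_\calP$ is a retract of the $\lambda$-ring
$\Ksp$.
\end{Theorem}

\begin{proof}
By Theorem \ref{thm:ufd} and induction on the dimension, there is a unique
multiplicative map $\phi:\calG\to\Lambda_\calP$ whose values on the three
kinds of basis elements are
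\[ \phi(S^nC)=1,\qquad \phi(S^nZ)=\sigma^n(\phi(Z)),\qquad \phi(P)=x_P. \]
For any irreducible $Y$, set $\phi(Y)=\phi(Y^\gt)$. By Lemma
\ref{lem:lang}(1), this is a multiplicative stable birational invariant.

We claim that $\phi(S^nY)=\sigma^n(\phi(Y))$. By Lemma \ref{lem:lang}(2), we
may assume that $Y$ is of general type. If $\dim Y\ge2$, the claim holds by
definition. If $\dim Y\le1$, then $(S^nY)^\gt$ is a point or a basis element
of the first kind, and both sides equal $1$.

By the theorem of Larsen and Lunts, there is a ring homomorphism
$\phi:K_0(Var)\to\Lambda_\calP$ with $\phi(\LL)=0$ and $\phi[Y]=\phi(Y)$ for
all smooth connected projective $Y$. For such $Y$, Shein's theorem and the
claim give $\phi[S^nY]=\sigma^n(\phi[Y])$. So the group homomorphisms
$\phi\circ\zeta_t$ and $\sigma_t\circ\phi$ agree on a set of generators of
$K_0(Var)$, and $\phi$ is a $\lambda$-measure.

Finally, choose a smooth projective variety in each class $P\in\calP$. The
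$\lambda$-ring map $\Lambda_\calP\to\Ksp$ sending $x_P$ to $[P]$ is a section
of $\phi$.
\end{proof}

We say that a variety is {\it built from curves} if it is birational to one
obtained from curves by finitely many products and symmetric powers. The
point counts as the empty product.

\begin{Proposition}\label{prop:wild}
Let $Y$ be a smooth connected projective variety such that $Y^\gt$ is not
built from curves. Then $s_\pi[Y]\ne0$ in $\Ksp/(\LL)$ for every partition
$\pi$, and $\zeta_t(Y)$ is not rational over this ring.
\end{Proposition}

\begin{proof}
For $r\ge1$, let $\nu_r:\Lambda_\calP\to\ZZ$ be the $\lambda$-ring map
sending every $x_P$ to $r$. For a positive integer $v$ and $n\ge1$ we have
$\sigma^n(v)=\binom{v+n-1}{n}\ge v$. By induction on the dimension,
$\nu_r\phi(Z)$ is a positive integer for all $Z\in\calG$.

If $Z$ is not built from curves, it has an indecomposable factor which is
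either primitive, or a symmetric power of a class which is not built from
curves. The same induction then gives $\nu_r\phi(Z)\ge r$. Now $s_\pi(v)$ is
the dimension of a Schur functor of $\CC^v$, which is nonzero if $\pi$ has at
most $v$ rows. Taking $r$ large, we get $s_\pi(\phi[Y])\ne0$.

If $\zeta_t(Y)$ were rational, its coefficients would eventually satisfy a
linear recurrence, and some Hankel determinant
$\det([S^{n+i+j}Y])_{i,j=1}^m$ would vanish. By the Jacobi--Trudi identity,
this determinant is $\pm s_\pi[Y]$ for the rectangular partition
$\pi=((n+m+1)^m)$.
\end{proof}

\begin{Theorem}\label{thm:criterion}
For a smooth projective variety $Y$ of general type, the following are
equivalent:
\begin{enumerate}
\item $Y$ is built from curves;
\item $[Y]$ is finite-dimensional in $\Ksp/(\LL)$;
\item $[Y]$ is Schur-finite in $\Ksp/(\LL)$;
\item $\zeta_t(Y)$ is rational over $\Ksp/(\LL)$.
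\end{enumerate}
If $\dim Y\le3$, the same holds with $\Ksp$ in place of $\Ksp/(\LL)$.
\end{Theorem}

\begin{proof}
Condition (2) implies (3) and (4). Each of these implies (1), in either ring,
by Proposition \ref{prop:wild}.

Modulo $\LL$, birational smooth projective varieties have the same class, and
a resolution of $S^nZ$ has class $\sigma^n[Z]$ when $Z$ is smooth and
projective. Since finite-dimensional elements are stable under products and
the $\sigma^n$, Example \ref{ex:curves} shows that (1) implies (2).

If $Y$ is built from curves and $\dim Y\le3$, then $Y$ is birational to a
product $Y_0$ of symmetric powers of smooth projective curves. By weak
factorization \cite{AKMW}, $[Y]-[Y_0]$ is a $\ZZ[\LL]$-linear combination of
classes of points and smooth projective curves. So $[Y]$ is already
finite-dimensional in $\Ksp$.
\end{proof}

\begin{Example}
The zeta function of a surface of general type is rational over $\Ksp$ if and
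only if the surface is birational to $C\times D$ or $S^2C$. It is irrational
for the Fermat surfaces of degree at least five, which are primitive. Their
Chow motives are nevertheless finite-dimensional, because these surfaces are
dominated by products of curves \cite{SK,Ki}.
\end{Example}

Grothendieck asked in \cite{Gr} how far the map from varieties to motives is
from being bijective. Mazza and Weibel \cite[\S2]{MW} exhibited a kernel by
comparing the zeta functions of a product of curves in the two rings. That
discrepancy disappears in $\Ksp$. Our two main theorems show that a large
kernel remains.

\begin{Corollary}
The kernel of $\Ksp\to K_0(\Mnum)$ contains an algebraically independent set
with the cardinality of the continuum. The kernel of $\Ksp\to K_0(\calM)$
contains an infinite algebraically independent set.
\end{Corollary}

\begin{proof}
Choose a smooth projective variety in each class $P\in\calP$. By Theorem
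\ref{thm:num}, there is a nonempty partition $\pi(P)$ such that
$y_P=s_{\pi(P)}[P]$ maps to zero in $K_0(\Mnum)$. The elements
$\phi(y_P)=s_{\pi(P)}(x_P)$ are nonconstant polynomials in disjoint sets of
variables, so the $y_P$ are algebraically independent. The first assertion
now follows from Example \ref{ex:prim}. For the second, apply the same
argument to the Fermat surfaces of degree at least five.
\end{proof}

\begin{Remark}
The measure $\phi$ kills $\LL$, and it takes the value $1$ on every smooth
connected projective variety which dominates no positive-dimensional variety
of general type. So it gives no information about $\Ksp[\LL^{-1}]$, or about
the class of a K3 surface in $\Ksp$.
\end{Remark}

\end{document}
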